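# Torelli groups of genus at least four are finitely presented

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Torelli group of a closed surface of genus $g\ge4$ is finitely presented, and more generally that it is of type $F_{g-2}$. We also prove that the Johnson kernel is finitely presented for $g\ge6$, and of type $F_m$ for $g\ge 2m+2$.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g$, let $\mathrm{Mod}$ be its mapping class group, and let $\Gamma=\mathrm{Sp}_{2g}(\mathbb Z)$. The *Torelli group* $\mathcal I=\mathcal I_g$ is the kernel of $\mathrm{Mod}\to\Gamma$. The *Johnson kernel* $\mathcal K_g\le \mathcal I_g$ is generated by the Dehn twists about separating curves. A group is of *type $F_m$* if it has a classifying space with finite $m$-skeleton. Thus $F_1$ means finitely generated and $F_2$ means finitely presented.

Whether $\mathcal I_g$ is finitely presented is an old problem ([Bi, Problem 29], [Ki, Problem 2.9]), recorded as open for all $g\ge3$ in [G3]. The best previous results are the following.

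* **Infiniteness.** The group $\mathcal I_2$ is free of infinite rank [Me]. Akita [A] proved that $H_*(\mathcal I_g;\mathbb Q)$ is infinite dimensional for $g\ge7$, and that $H_*(\mathcal K_g;\mathbb Q)$ is infinite dimensional for $g\ge3$. By Bestvina–Bux–Margalit [BBM] and Gaifullin [G1], $H_k(\mathcal I_g;\mathbb Z)$ is not finitely generated for $2g-3\le k\le 3g-5$.
* **Finite generation.** Johnson [J1] proved that $\mathcal I_g$ is finitely generated for $g\ge3$. Church–Ershov–Putman [CEP], following Ershov–He [EH], proved that $\mathcal K_g$ is finitely generated for $g\ge4$.
* **Homology.** After work of Minahan and Putman [MP] on $H_2(\mathcal I_g;\mathbb Q)$, Gaifullin proved that $H_k(\mathcal I_g;\mathbb Z)$ is finitely generated for $k\le g-2$ [G2] and for $(g,k)=(3,2)$ [G3].

Finite generation of homology implies neither finite presentability nor the weaker property $FP_2$. Our main result is the following.

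**Theorem A.** *For $g\ge4$ the Torelli group $\mathcal I_g$ is finitely presented. Moreover, it is of type $F_{g-2}$.*

The same follows for the groups $\mathcal I^n_{g,r}$ of [A], with marked points and discs. Each is an extension of $\mathcal I_g$ by a partially framed surface braid group, and such braid groups are of type $F_\infty$.

**Theorem B.** *If $m\geq1$ and $g\ge 2m+2$, then every subgroup of $\mathcal I_g$ containing $[\mathcal I_g,\mathcal I_g]$ is of type $F_m$. In particular, $\mathcal K_g$ is finitely presented for $g\ge6$.*

By Theorem A and [G1], the largest $m$ for which $\mathcal I_g$ is of type $F_m$ lies between $g-2$ and $2g-4$. We do not determine it exactly, and we do not decide whether $\mathcal I_3$ is finitely presented.

Fix a primitive class $x\in H_1(\Sigma;\mathbb Z)$. Putman's *complex of homologous curves* $\mathcal C$ is the flag complex whose vertices are the isotopy classes of oriented simple closed curves representing $x$, with adjacency given by disjointness. We need the following new fact about it.

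**Theorem C.** *For $g\ge4$ the complex $\mathcal C$ is simply connected.*

**Method.** The idea of combining the action on $\mathcal C$ with bounded generation of $\Gamma$ is Gaifullin's [G2]. He applies it to the $\Gamma$-modules $H_k(\mathcal I;\mathbb Z)$. We apply it to the relations of $\mathcal I$. Theorem C implies that the translates of one relation by all powers of a Dehn twist follow from finitely many relations.

The obstacle is that $\Gamma$ does not act on the relations. Only a free group does, and each relator of $\Gamma$ contributes an error. In Section 3 we control all these errors at once, using centrality of $K_2$ over an infinite product of copies of $\mathbb Z$.

From now on $g\ge4$.

## 2. Quoted results

**(Q1)** The groups $\mathrm{Mod}$ and $\Gamma$ are of type $F_\infty$ (Harvey, Borel–Serre; see [A, §2]). The group $\mathcal I$ is torsion-free and finitely generated [J1]. A finitely presented group of type $FP_m$ is of type $F_m$ [Br, Ch. VIII].

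**(Q2)** (Tavgen [T].) For a root $\alpha$ of type $C_g$, let $u_\alpha(a)\in\Gamma$, $a\in\mathbb Z$, be the elementary root matrices. There is $n_0$ such that every element of $\Gamma$ is a product of at most $n_0$ of these.

**(Q3)** (Lavrenov [L].) Let $A$ be any commutative ring. The Steinberg group $\mathrm{St}(C_g,A)$ has generators $u_\alpha(\xi)$, $\xi\in A$, and relations
$$u_\alpha(\xi)u_\alpha(\eta)=u_\alpha(\xi+\eta),\qquad [u_\alpha(\xi),u_\beta(\eta)]=\prod_{i,j>0}u_{i\alpha+j\beta}(N_{\alpha\beta ij}\xi^i\eta^j)\quad(\alpha\ne\pm\beta),$$
with Chevalley's integer constants. The kernel of $\mathrm{St}(C_g,A)\to \mathrm{Sp}_{2g}(A)$ is central.

**(Q4)** (The asymmetric 1-2-3 theorem [BHMS].) Suppose two finitely presented groups surject onto a group of type $F_3$, and one of the two kernels is finitely generated. Then the fibre product is finitely presented.

**(Q5)** (Harer; see [W, Theorem 4.8].) Let $S$ be a compact connected oriented surface of genus $h$. Let $\Delta_0,\Delta_1\subset\partial S$ be disjoint nonempty finite sets whose union meets exactly $q$ boundary circles. The complex of systems of arcs from $\Delta_0$ to $\Delta_1$, disjoint except at endpoints and with connected complement, is $(2h+q-3)$-connected.

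**(Q6)** The complex $\mathcal C$ is connected (Putman; see [HM]). Moreover $\widetilde H_i(\mathcal C;\mathbb Z)=0$ for $i\le g-3$ (Minahan [Mi]).

Minahan's theorem is not needed for finite presentability. The complex of cycles is recalled in §4.2, and the further results used for Theorem B are stated in Section 7.

## 3. A finiteness principle

Let $\Phi$ be a finitely generated group and $\pi:\Phi\to\Gamma$ a surjection with kernel $\Psi$. Suppose that $\Phi$ acts on a group $P$, and that $P\rtimes\Phi$ acts on a group $R$ by automorphisms. In the main application, $P$ is a free group mapping onto $\mathcal I$ and $R$ is the group of relations.

A *$P$-subgroup* is a $P$-invariant subgroup of $R$. The group $\Phi$ permutes the $P$-subgroups. For $E\subset\Phi$ and $Q\subset R$, let $E\cdot Q$ be the $P$-subgroup generated by the sets $e(Q)$, $e\in E$. Put
$$\Psi[Q]=\{\rho\in\Psi:\ \rho(J)=J\text{ for every $P$-subgroup }J\supset Q\}.$$
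This is a subgroup of $\Psi$. It increases with $Q$, and $w\Psi[Q]w^{-1}=\Psi[w(Q)]$ for $w\in\Phi$.

We use three notions of boundedness.

* A set $Q\subset R$ is *small* if it lies in a subgroup generated by finitely many $P$-orbits.
* A set $E\subset\Phi$ is *tame* if $E\cdot Q$ is small whenever $Q$ is small.
* A set $D\subset\Psi$ is *controlled* if $D\subset\Psi[Q]$ for some small $Q$.

The following facts are immediate from the definitions.

(a) Finite subsets of $\Phi$ are tame. Subsets, finite unions and finite products of tame sets are tame.

(b) A finite union of controlled sets generates a controlled subgroup. Controlled sets are tame.

(c) If $D$ is controlled and $E$ is tame, then $\{e\rho e^{-1}:e\in E,\ \rho\in D\}$ is controlled.

**Theorem 3.1.** *Assume:*

* **(H1)** *$R=\Phi\cdot Q_0$ for some small $Q_0$;*
* **(H2)** *each element of $\Psi$ is controlled;*
* **(H3)** *there is $t\in\Phi$ such that $\langle t\rangle$ is tame and $\pi(t)$ is the transvection along a primitive vector.*

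*Then $R$ is generated by finitely many $P$-orbits.*

**Lemma 3.2.** *Assume (H2). Let $H\le\Phi$ be finitely generated and tame. If $\langle y\rangle$ is tame and $\pi(y)$ normalizes $\pi(H)$, then $\langle H,y\rangle$ is tame.*

*Proof.* For each of the finitely many generators $h$ of $H$ we have $y^{\pm1}hy^{\mp1}\in H\Psi$. By (H2) there is a small $Q_1$ with $y^{\pm1}Hy^{\mp1}\subset\langle H,\Psi[Q_1]\rangle$.

Given a small $Q\supset Q_1$, put $Q'=\langle y\rangle\cdot Q$ and $J=H\cdot Q'$. Then $J$ is small, and it is invariant under both $H$ and $\Psi[Q_1]$. Hence
$$y^{\pm1}(J)=(y^{\pm1}Hy^{\mp1})\cdot Q'\subset J.$$
So $J$ is $\langle H,y\rangle$-invariant and contains $Q$. ∎

*Proof of Theorem 3.1.*

**Step 1: tame lifts of root elements.** The transvections $t_a$ along primitive vectors $a$ are all conjugate. By (H3) and (a), each has a lift generating a tame subgroup.

For a long root $\alpha$ we have $u_\alpha(1)=t_a^{\pm1}$ with $a$ a basis vector. For a short root we have $u_\alpha(1)=(t_{a+b}t_a^{-1}t_b^{-1})^{\pm1}$, where $a,b$ are distinct orthogonal members of the symplectic basis. These three transvections commute, so by Lemma 3.2 their chosen lifts generate a tame subgroup.

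Thus every $u_\alpha(1)$ has a lift $y_\alpha\in\Phi$ with $\langle y_\alpha\rangle$ tame. Let $W_n$ be the set of products of at most $n$ elements of the form $y_\alpha^a$, $a\in\mathbb Z$. By (a), each $W_n$ is tame.

**Step 2: the Steinberg relators are controlled.** Choose a system of positive roots and list them in order of nonincreasing height. Each $u_\alpha(1)$ in the list normalizes the subgroup generated by the preceding ones. By Lemma 3.2, the group $U=\langle y_\alpha:\alpha>0\rangle$ is tame.

The group $\pi(U)$ is finitely generated and nilpotent, hence finitely presented. So $U\cap\Psi$ is the normal closure in $U$ of a finite set. It is controlled by (H2), (b) and (c).

Let $D$ be the union of the groups $U\cap\Psi$ over the finitely many positive systems. Then $D$ is controlled. Any two non-opposite roots lie in a common positive system. Therefore the substitution $u_\alpha(a)\mapsto y_\alpha^a$ sends every Steinberg relator over $\mathbb Z$ into $D$.

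**Step 3: uniform centrality.** Put $n=2n_0+1$ and $B=\Psi\cap W_n$. We claim that
$$D'=\{y\rho y^{-1}\rho^{-1}:\ y=y_\alpha^{\pm1}\text{ for some root }\alpha,\ \rho\in B\}$$
is controlled.

By (b) we may fix $y=y_\alpha^{\pm1}$ and roots $\alpha_1,\dots,\alpha_n$, and consider only elements $\rho=y_{\alpha_1}^{a_1}\cdots y_{\alpha_n}^{a_n}$. Let $I\subset\mathbb Z^n$ be the set of tuples $a=(a_1,\dots,a_n)$ for which this product lies in $\Psi$. Let $A$ be the ring of all functions $I\to\mathbb Z$, and let $\xi_i\in A$ be the $i$-th coordinate function.

The word $\omega=u_{\alpha_1}(\xi_1)\cdots u_{\alpha_n}(\xi_n)$ represents the identity matrix in $\mathrm{Sp}_{2g}(A)$. By (Q3), in the free group on the symbols $u_\beta(\xi)$ there is an identity
$$u_\alpha(\pm1)\,\omega\, u_\alpha(\pm1)^{-1}\omega^{-1}=\prod_{j=1}^N w_jr_j^{\pm1}w_j^{-1},$$
where the $r_j$ are Steinberg relators over $A$. Let $\ell$ bound the lengths of the words $w_j$.

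For $a\in I$, apply the homomorphism $u_\beta(\xi)\mapsto y_\beta^{\xi(a)}$ to this identity. It expresses $y\rho y^{-1}\rho^{-1}$ as a product of $W_\ell$-conjugates of elements of $D$. Since $\ell$ does not depend on $a$, the claim follows from (b) and (c).

**Step 4: a small invariant subgroup.** Let $\Phi'$ be generated by all the $y_\alpha$. It surjects onto $\Gamma$, so $\Phi$ is generated by $\Phi'$ and a finite subset of $\Psi$. Enlarge $Q_0$ so that this subset lies in $\Psi[Q_0]$. Then $\Phi'\cdot Q_0$ is $\Phi$-invariant, so it equals $R$.

By (Q2), $W_{n_0}$ contains a transversal for $\Psi\cap\Phi'$ in $\Phi'$, which we take to contain $1$. The corresponding Schreier generators lie in $B$. Hence $\Psi\cap\Phi'=\langle B\rangle$ and $\Phi'=\langle B\rangle W_{n_0}$.

Choose a *finite* set $Z\subset R$ so large that the $P$-subgroup it generates contains $W_{n_0}\cdot Q_0$, and so large that $D'\subset\Psi[Z]$. Then $R=\langle B\rangle\cdot Z$. The set $\bigcup_\alpha y_\alpha^{\pm1}(Z)$ is finite. It is therefore contained in
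$$J=K\cdot Z$$
for some subgroup $K$ generated by *finitely many* elements of $B$. By (H2) and (b), $K$ is tame, so $J$ is small.

Now $J$ is invariant under $K$. It is also invariant under $D'$, because it contains $Z$. Hence it is invariant under $yKy^{-1}$ for each $y=y_\alpha^{\pm1}$. It follows that
$$y(J)=(yKy^{-1})\cdot y(Z)\subset J.$$
Thus $J$ is $\Phi'$-invariant and contains $Q_0$. So $J=R$, and $R$ is small. ∎

## 4. Proof of Theorem C

As in [HM] and [Mi], we compare $\mathcal C$ with the complex of cycles by means of a weight function. Curves and arcs are considered up to isotopy and are realized in minimal position.

### 4.1. Merging curves

A *cobordism* is a compact connected oriented surface $S$, of genus $h$, whose boundary circles are divided into $p\ge1$ *incoming* and $q\ge1$ *outgoing* circles. A *merging curve* is a separating simple closed curve one of whose sides, the *inside*, contains at least two outgoing circles and no incoming circle. If $p=1$, it is allowed to be parallel to the incoming circle.

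Let $K(S)$ be the flag complex of merging curves, with adjacency given by disjointness. The insides of adjacent curves are nested or disjoint.

**Lemma 4.1.** *Let $q\ge2$. Then $K(S)$ is nonempty. It is connected if $p=1$ or $h+q\ge3$. It is simply connected if $h+q\ge4$.*

*Proof.* Nonemptiness is clear, and for $p=1$ the complex is a cone.

*An arc complex.* Mark a point on each outgoing circle. Let $\mathcal A(S)$ be the complex of arc systems with connected complement in which each arc joins two different marked points. We claim that $\mathcal A(S)$ is $(2h+q-3)$-connected.

By (Q5), this holds for the full subcomplex $\mathcal A_1$ on the arcs that end at the first marked point. Let $\sigma$ be a $d$-simplex with no vertex in $\mathcal A_1$. Then $L_\sigma=\mathrm{lk}(\sigma)\cap\mathcal A_1$ is a complex as in (Q5) for the surface cut along $\sigma$. By Euler characteristic, cutting lowers the number $2h+q$ by $d+1$. So $\partial\sigma*L_\sigma$ is $(2h+q-4)$-connected. We obtain $\mathcal A(S)$ from $\mathcal A_1$ by attaching the contractible complexes $\sigma*L_\sigma$ along $\partial\sigma*L_\sigma$, in order of increasing $d$. This proves the claim.

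Say that a merging curve *encloses* whatever lies in its inside. Call it *maximal* if its inside has genus $h$ and contains all outgoing circles. Every simplex of $\mathcal A(S)$ is enclosed by a maximal curve: join the incoming circles by a tree of arcs in the complement, and take the boundary of a neighbourhood. In the same way, the insides of the curves of any simplex of $K(S)$ lie in the inside of one maximal curve.

An arc $\alpha$, together with the two circles it joins, has a pair of pants as neighbourhood. Let $\hat\alpha\in K(S)$ be its third boundary curve. If $\kappa$ encloses $\alpha$, then $\hat\alpha$ is adjacent or equal to $\kappa$. So an edge $\sigma=\{\alpha,\alpha'\}$ of $\mathcal A(S)$ and a curve $\kappa$ enclosing it give a path
$$\hat\alpha,\ \kappa,\ \hat\alpha'. \tag{1}$$
Every merging curve encloses an arc, and $\mathcal A(S)$ is connected when $h+q\ge3$. Hence $K(S)$ is then connected.

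*Independence of $\kappa$.* Now let $h+q\ge4$. We claim that the homotopy class of (1), relative to its endpoints, does not depend on $\kappa$. Since $K(S)$ is flag, adjacent curves enclosing $\sigma$ give the same class. There are three cases.

1. *The arcs share at most one endpoint.* If they share none, then (1) is homotopic to the edge $\hat\alpha\hat\alpha'$. If they share one, take a neighbourhood of $\sigma$ and the three circles it meets. Its frontier is a merging curve that encloses $\sigma$ and is adjacent or equal to every $\kappa$.

2. *They share both endpoints, and $q=2$.* Remove a neighbourhood of $\sigma$ and the outgoing circles. This leaves a cobordism $S'$ of genus $h-1\ge1$ with two outgoing circles. The curves enclosing $\sigma$ are the vertices of $K(S')$, which is connected.

3. *They share both endpoints, and $q\ge3$.* Then $h\ge1$. Fix a third marked point $z$. Let $L$ be the full subcomplex of $\mathrm{lk}(\sigma)$ on the arcs ending at $z$. By (Q5) it is $(2h+q-5)$-connected, hence connected.

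   For a vertex $\beta\in L$, case 1 applies to $\{\alpha,\beta\}$ and $\{\beta,\alpha'\}$. Concatenating gives a class $c_\beta$ of paths from $\hat\alpha$ to $\hat\alpha'$. It equals the class of (1) whenever $\kappa$ encloses $\sigma\cup\beta$. Two adjacent vertices of $L$ admit a common such $\kappa$, so $c_\beta$ is independent of $\beta$. Finally, any $\kappa$ enclosing $\sigma$ may be replaced by a maximal one, and this encloses $\sigma\cup\beta$ for some $\beta\in L$.

*Conclusion.* The paths (1) define a map $f$ from the 1-skeleton of $\mathcal A(S)$ to $K(S)$. By the claim it extends over triangles, since each triangle is enclosed by one curve. As $\mathcal A(S)$ is simply connected, it remains to show that every edge loop in $K(S)$ is homotopic to the image of a loop under $f$.

Between consecutive vertices with disjoint insides, insert a maximal curve enclosing both. Consecutive insides are now nested. Between each two consecutive vertices, insert $\hat\alpha$ for an arc $\alpha$ enclosed by both. The loop is now a concatenation of paths $\hat\alpha,\kappa,\hat\alpha'$ with $\kappa$ enclosing $\alpha$ and $\alpha'$, and we may replace each $\kappa$ by a maximal curve.

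The arc complex of the inside of a maximal curve is connected. Join $\alpha$ to $\alpha'$ by a path in it. By the claim, the image of this path under $f$ is homotopic to $\hat\alpha,\kappa,\hat\alpha'$. ∎

### 4.2. The complex of cycles

We use the following facts from [BBM], in the form given in [HM, §§2–3].

An oriented multicurve is also co-oriented, so its dual graph is directed. The multicurve is *reduced* if this graph is strongly connected. The points of the *complex of cycles* $\mathcal B$ are the positively weighted reduced multicurves representing $x$. **The complex $\mathcal B$ is contractible.** Its cells are compact convex polytopes. We identify a cell with the multicurve supporting its interior points, so that the face relation is inclusion.

Cutting $\Sigma$ along a $d$-cell gives $d+1$ cobordisms, called its *regions*. For a region $Z$, put
$$\partial Z=(\text{sum of incoming circles})-(\text{sum of outgoing circles}).$$
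The vectors $\partial Z$ span the directions tangent to the cell, and their only relation is $\sum_Z\partial Z=0$.

The total weight $W$ is affine on cells and is a positive integer at each vertex. We have $W^{-1}(1)=\mathcal C$. The derivative of $W$ along $\partial Z$ is $p(Z)-q(Z)$.

We will use the following observation repeatedly.

> $(*)$ If $\tau$ is a cell and $\kappa$ is a system of disjoint merging curves in its regions, co-oriented towards their insides, then $\tau\cup\kappa$ is a cell.

Here a curve parallel to an incoming circle is identified with that circle. To prove $(*)$, add the curves one at a time, outermost first. Each addition splits a vertex of the dual graph into a directed edge. All old incoming edges arrive at its tail, and some outgoing edges leave from its head. This preserves strong connectivity. Adding a small multiple of $\partial(\text{inside})$ gives the new curve positive weight. Note that it also lowers $W$.

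Call a cell $\sigma$ *level* if $W$ is constant on it, that is, if $p=q$ for all its regions. Let $\sigma$ be level of weight $w\ge2$. Some region has $q\ge2$. Otherwise all curves of $\sigma$ would be homologous, and $x$ would be divisible by $w$.

Let $K(\sigma)$ be the join of the complexes $K(Z)$ over the regions of $\sigma$. It is nonempty. Define the poset
$$D(\sigma)=\{\text{cells }\tau\supset\sigma:\ \min\nolimits_\tau W<w\}.$$
By $(*)$, the rule $j(\kappa)=\sigma\cup\kappa$ is a poset map from the simplices of $K(\sigma)$ to $D(\sigma)$.

**Lemma 4.2.** *The map $j$ is surjective on components. If $\sigma$ is a vertex, then $D(\sigma)$ is simply connected.*

*Proof.* By convexity, each $\tau\in D(\sigma)$ has a face $e\in D(\sigma)$ of dimension $\dim\sigma+1$. In $e$, one region of $\sigma$ is split in two. Modulo directions tangent to $\sigma$, the direction from $\sigma$ into $e$ is $\partial A$ for one of the two pieces, $A=A_e$.

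All new curves acquire positive weight, so they are all incoming circles of $A$. Hence $K(A)\subset K(\sigma)$. Since $W$ decreases, $q(A)>p(A)\geq 1$. So either $q(A)\ge3$, or $q(A)=2$ and $p(A)=1$. By Lemma 4.1, $K(A)$ is nonempty and connected. The inclusions
$$\sigma\cup\kappa\ \subset\ e\cup\kappa\ \supset\ e\qquad(\kappa\text{ a simplex of }K(A_e)) \tag{2}$$
give a homotopy from $j|_{K(A_e)}$ to the constant map at $e$. This proves the first assertion.

Now let $\sigma=v$ be a vertex. Its only region has $h+q=g\ge4$, so $K(v)$ is simply connected. It suffices to show that every loop in $D(v)$ is homotopic to the image of a loop under $j$.

The minimal elements of $D(v)$ are the edges descending from $v$. Any two of these in a cell $\tau$ are joined by a chain of such edges, with consecutive ones lying in a common 2-face of $\tau$. Indeed, the vertices of a convex polytope that lie in an open half-space span a connected graph, and we apply this to the vertex figure of $\tau$ at $v$. So every loop in $D(v)$ is homotopic to a concatenation of paths $e\subset\tau\supset e'$, where $e\ne e'$ are descending edges and $\tau$ is a 2-cell.

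Consider one such path, and put $A=A_e$ and $A'=A_{e'}$. Every curve of $\tau\setminus v$ has different regions of $\tau$ on its two sides, since its weight is not constant on $\tau$. We may regard $A$ and $A'$ as nonempty proper subsets of the set of three regions of $\tau$. They are neither equal nor complementary. There are two possibilities.

* They are disjoint. Then each is a single region. Choose vertices $\kappa\in K(A)$ and $\kappa'\in K(A')$.
* They meet in a single region $Z$. Then $\partial Z$ is $\partial A$, $\partial A'$ or $\partial A+\partial A'$. In each case $q(Z)>p(Z)$, and all outgoing circles of $Z$ belong to $v$. Choose a vertex $\kappa=\kappa'\in K(Z)\subset K(A)\cap K(A')$.

In both cases $\tau\cup\kappa\cup\kappa'$ is a cell, by $(*)$. It is a common upper bound for the path $e\subset\tau\supset e'$ and the path
$$e\subset e\cup\kappa\supset v\cup\kappa\subset v\cup\kappa\cup\kappa'\supset v\cup\kappa'\subset e'\cup\kappa'\supset e'.$$
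So we may replace the first path by the second.

The loop now consists of images of paths in $K(v)$, together with detours through edges $e$ along (2). Each detour joins the images of two vertices of $K(A_e)$. Since $K(A_e)$ is connected, (2) shows that the detour is homotopic to the image of a path in $K(A_e)$. ∎

### 4.3. Extending covering spaces

Let $\mathcal P_w$ be the poset of cells with $\min W\le w$, and let $\mathcal L_w$ be the poset of level cells of weight $w$. For $\tau\in\mathcal P_w$, the faces of $\tau$ lying in $\mathcal P_{w-1}\cup\mathcal L_w$ have a largest element. It is either $\tau$ or the face on which $W$ is minimal. By Quillen's fibre lemma, the inclusion
$$\mathcal P_{w-1}\cup\mathcal L_w\subset\mathcal P_w$$
is a homotopy equivalence. In particular $\mathcal P_1\simeq\mathcal C$.

We show that for $w\ge2$ every covering space of $\mathcal P_{w-1}$ extends over $\mathcal P_{w-1}\cup\mathcal L_w$. It follows that every covering of $\mathcal C$ extends over the contractible space $\bigcup_w\mathcal P_w\simeq\mathcal B$, and so is trivial. Since $\mathcal C$ is connected, this will prove Theorem C.

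View a covering of a poset as a functor to sets and bijections. By a *trivialization* we mean a partition of a covering into global sections. Over a connected base there is at most one.

For $\sigma\in\mathcal L_w$, the elements of $\mathcal P_{w-1}$ comparable to $\sigma$ form the nonempty poset $D(\sigma)$. It is enough to trivialize the covering over each $D(\sigma)$, compatibly with the inclusions $D(\sigma')\subset D(\sigma)$ for $\sigma\subset\sigma'$. We can then define the fibre over $\sigma$ to be the set of sections in the trivialization.

For each vertex $v\in\mathcal L_w$, Lemma 4.2 gives a unique trivialization over $D(v)$. Cells have connected 1-skeleta. So it remains to check that, for a level edge $e$ with endpoints $v,v'$, the two trivializations agree over $D(e)$.

This is automatic if $D(e)$ is connected, and so by Lemma 4.2 if $K(e)$ is connected. Let $Z_0,Z_1$ be the regions of $e$, with $q(Z_0)\ge2$. By Lemma 4.1, $K(e)=K(Z_0)*K(Z_1)$ is connected unless $Z_0$ is a four-holed sphere and $q(Z_1)=1$.

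In that remaining case $Z_1$ has genus $g-2\ge2$ and is bounded by two homologous curves $a,a'$. Choose a third homologous curve $a''$ that cuts $Z_1$ into two pieces of positive genus. Then $\Delta=e\cup a''$ is a level triangle. Its other two edges are obtained by omitting $a$ or $a'$. Each of them has a region with $q=2$ and positive genus, so the trivializations agree along these two edges.

Hence the trivializations from $v$ and $v'$ agree over $D(\Delta)$. Finally $K(\Delta)=K(Z_0)=K(e)$, so by Lemma 4.2 the subposet $D(\Delta)$ meets every component of $D(e)$. The trivializations therefore agree over $D(e)$. This proves Theorem C. ∎

## 5. The Torelli group is finitely presented

Write $T_c$ for the Dehn twist about a curve $c$. Fix a vertex $v$ of $\mathcal C$. Choose a free group $\Phi$ of finite rank and a surjection $\Phi\to\mathrm{Mod}$ that sends one basis element $t$ to $T_v$. Let $\pi:\Phi\to\Gamma$ be the composite, and let $\Psi$ be its kernel. The group $\Phi$ acts on $\mathcal I$ by conjugation.

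Suppose $\mathcal I$ is generated by $r$ elements, and let $F$ be free of rank $2r$. Call a surjection $F\to\mathcal I$ *padded* if it kills the last $r$ basis elements. Any two padded surjections differ by an automorphism of $F$. Indeed, for generating $r$-tuples $\mathbf a,\mathbf b$, Nielsen moves give
$$(\mathbf a,\mathbf 1)\sim(\mathbf a,\mathbf b)\sim(\mathbf 1,\mathbf b)\sim(\mathbf b,\mathbf 1).$$

Fix a padded surjection $\epsilon:F\to\mathcal I$. Then every automorphism of $\mathcal I$ lifts to an automorphism of $F$. Since $\Phi$ is free, its action lifts to $F$.

We apply Theorem 3.1 to $R=\ker\epsilon$, with $P=F$ acting by conjugation. Its conclusion says precisely that $\mathcal I$ is finitely presented.

**(H1).** The group $\mathcal I\rtimes\Phi$ is the fibre product $\mathrm{Mod}\times_\Gamma\Phi$. It is finitely presented by (Q1) and (Q4). So $R=\ker(F\rtimes\Phi\to\mathcal I\rtimes\Phi)$ is the normal closure of a finite set in $F\rtimes\Phi$.

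**(H2).** An element $\rho\in\Psi$ acts on $\mathcal I$ as conjugation by $\epsilon(u)$ for some $u\in F$. Let $Q\subset R$ consist of the elements $\rho(s)(usu^{-1})^{-1}$, where $s$ runs over the basis of $F$. If $J\supset Q$ is normal in $F$, then $\rho(f)\equiv ufu^{-1}\pmod J$ for all $f\in F$. Hence $f\in J$ if and only if $\rho(f)\in J$. So $\rho\in\Psi[Q]$.

For (H3) we need a lemma.

**Lemma 5.1.** *The group $\mathcal I$ is a direct limit of finitely presented groups $N_i$ with compatible automorphisms $\theta$, which induce conjugation by $T_v$ in the limit.*

*Proof.* The group $\mathcal I$ is transitive on the vertices of $\mathcal C$. This is because $\mathrm{Mod}$ is transitive on oriented nonseparating curves, and the stabilizer of $v$ surjects onto the stabilizer of $x$ in $\Gamma$. Put
$$\Omega=\{a\in\mathcal I:\ av\text{ is equal or adjacent to }v\}.$$

Macbeath's theorem [Ma] concerns a group acting on a simply connected space that is covered by the translates of a path-connected open set $O$. The group is then generated by the elements $a$ with $O\cap aO\neq\emptyset$, with one defining relation $a\cdot b=ab$ whenever $O\cap aO\cap abO\ne\emptyset$. By Theorem C we may apply this to the open star of $v$. As $\mathcal C$ is flag, we get
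$$\mathcal I=\langle\, [a],\ a\in\Omega\ \mid\ [a][b]=[ab]\text{ whenever }a,b,ab\in\Omega\,\rangle.$$

For $a\in\Omega$ put $d_a=T_vT_{av}^{-1}$. This element of $\mathcal I$ fixes $v$, and $T_vaT_v^{-1}=d_aa$. Add generators $\delta_a$ representing the $d_a$, and consider the following finite *packets* of relations.

* For each $a\in\Omega$:
$$\delta_a=[d_a],\qquad \delta_{d_a}=1.$$
* For each pair $a,b$ with $a,b,ab\in\Omega$:
$$[a][b]=[ab],\qquad [a]\delta_b[a]^{-1}=\delta_a^{-1}\delta_{ab},\qquad \delta_a\delta_{ab}=\delta_{ab}\delta_a.$$

These relations hold in $\mathcal I$, because $ad_ba^{-1}=T_{av}T_{abv}^{-1}$ and the twists about $v$, $av$ and $abv$ commute. They include Macbeath's relations and the definitions of the $\delta_a$. So they present $\mathcal I$.

Define an automorphism of the free group on these generators by
$$\theta([a])=\delta_a[a],\qquad \theta(\delta_a)=\delta_a.$$
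Each power $\theta^n$, $n\in\mathbb Z$, sends every packet to consequences of that same packet. For the relation $[a][b]=[ab]$, this is the computation
$$\delta_a^n[a]\,\delta_b^n[b]=\delta_a^n(\delta_a^{-1}\delta_{ab})^n[a][b]=\delta_{ab}^n[ab].$$
For the other relations it is immediate.

Now let the $N_i$ be the groups defined by finitely many pairs of generators $[a],\delta_a$ and finitely many packets involving only those generators. ∎

**(H3).** Let $Z\subset R$ be finite. Lift $\epsilon$ to a homomorphism $f:F\to N_i$. After increasing $i$, we may assume that $f(Z)=1$, and that $f\circ t=\theta\circ f$ on the basis of $F$ and hence on all of $F$. Then $\langle t\rangle\cdot Z\subset\ker f$.

It remains to see that $\ker f$ is small. The group $\mathcal I$ is the direct limit of the groups $F/J$, where $J\le R$ runs over the normal closures of finite sets. Since $N_i$ is finitely presented, the map $N_i\to\mathcal I$ lifts to some $F/J$. After enlarging $J$, the composite $F\to N_i\to F/J$ is the quotient map. So $\ker f\subset J$.

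All three hypotheses of Theorem 3.1 hold. Therefore $\mathcal I$ is finitely presented. ∎

## 6. Higher finiteness

Suppose that $\mathcal I$ is of type $FP_k$, where $2\le k\le g-3$. We show that it is of type $FP_{k+1}$. By induction, Section 5 and (Q1), this completes the proof of Theorem A.

Keep $\Phi$ and $t$ as in Section 5, and put $G=\mathcal I\rtimes\Phi$. We first construct an exact sequence of $G$-modules
$$0\to R\to C_k\to\cdots\to C_0\to\mathbb Z\to0 \tag{3}$$
in which each $C_i$ is finitely generated and free over $\mathbb Z\mathcal I$.

Let $V$ be a $G$-module generated by $r$ elements over $\mathbb Z\mathcal I$. Choose a surjection $\epsilon:C=(\mathbb Z\mathcal I)^{2r}\to V$ that kills the last $r$ basis vectors. For a basis element $s$ of $\Phi$, let $s_*$ be its coordinatewise action on $C$. Then $s\epsilon s_*^{-1}$ is another such $\mathbb Z\mathcal I$-linear surjection. As in Section 5, it equals $\epsilon a_s$ for a linear automorphism $a_s$ of $C$. Letting $s$ act by $a_ss_*$ makes $C$ a $G$-module and $\epsilon$ equivariant.

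Start with $V=\mathbb Z$ and iterate on kernels. Property $FP_k$ allows this to continue through $C_k$, which gives (3).

We apply Theorem 3.1 to this $R$, with $P=\mathcal I$. Its conclusion is that $R$ is finitely generated over $\mathbb Z\mathcal I$, which gives $FP_{k+1}$.

**(H2).** For $\rho\in\Psi$, let $\bar\rho\in\mathcal I$ be its image in $\mathrm{Mod}$, and put $\hat\rho=\bar\rho^{-1}\rho\in G$. These elements form the kernel of $G\to\mathrm{Mod}$, and they centralize $\mathcal I$.

So $\hat\rho-1$ is a $\mathbb Z\mathcal I$-linear endomorphism of (3) that vanishes on $\mathbb Z$. The usual construction of a chain homotopy gives a linear map $C_k\to R$ whose restriction to $R$ is $\hat\rho-1$. Hence $Q=(\hat\rho-1)R$ is small. Every submodule containing $Q$ is invariant under $\hat\rho^{\pm1}$, and so under $\rho^{\pm1}$.

**(H1).** This follows from the fibre product theorem of Cohen and Shusterman [CS], but we give a direct proof.

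The kernel of $G\to\mathrm{Mod}$ is normally generated by finitely many elements $\hat\rho$, and each $(\hat\rho-1)R$ is small. So $V_J=R/J$ is a $\mathrm{Mod}$-module for all sufficiently large finitely generated $G$-submodules $J\subset R$. The direct limit of the $V_J$ is zero.

For a group of type $FP_n$, cohomology in degrees at most $n$ takes direct systems with limit zero to direct systems with limit zero. Hence
$$\varinjlim H^{k+1}(\mathrm{Mod};V_J)=0,\qquad \varinjlim H^p\big(\Gamma;H^q(\mathcal I;V_J)\big)=0\quad(q\le k,\text{ all }p).$$
The limit of the Lyndon–Hochschild–Serre spectral sequences now gives
$$\varinjlim H^{k+1}(\mathcal I;V_J)^\Gamma=0.$$

By (3), $H^{k+1}(\mathcal I;V_J)$ is the cokernel of $\mathrm{Hom}_{\mathcal I}(C_k,V_J)\to\mathrm{Hom}_{\mathcal I}(R,V_J)$. The projections $R\to V_J$ are $G$-equivariant, so they define compatible $\Gamma$-invariant classes. One of these classes must vanish. For that $J$ the projection extends to $C_k$, so $R/J$ is finitely generated. Thus $R$ is finitely generated over $\mathbb ZG$.

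**(H3).** We use Novikov homology, in the spirit of Sikorav's finiteness criterion. Put
$$G_t=\mathcal I\rtimes\langle t\rangle\cong\langle\mathcal I,T_v\rangle\le\mathrm{Mod}.$$
Let $\Lambda\supset \mathbb ZG_t$ be the ring of series $\sum_{n}t^na_n$ with $a_n\in\mathbb Z\mathcal I$ and $a_n=0$ for $n\ll0$. Call a $G_t$-module $V$ *acyclic* if $\mathrm{Tor}^{\mathbb ZG_t}_i(\Lambda,V)=0$ for all $i\ge0$.

*The simplicial chain modules of $\mathcal C$ are acyclic.* The group $G_t$ acts on $\mathcal C$, and it acts trivially on $x^\perp\subset H_1(\Sigma)$. The regions of a simplex $\sigma$ carry distinct subgroups of $x^\perp$. So the stabilizer $G_\sigma$ of $\sigma$ in $G_t$ preserves each region, and therefore each curve $c\in\sigma$.

The twist $T_c$ is thus central in $G_\sigma$. It lies in $t\mathcal I$, so $1-T_c$ is a unit of $\Lambda$. Multiplication by $1-T_c$ on $\mathrm{Tor}_*^{\mathbb ZG_\sigma}(\Lambda,\mathbb Z)$ is both zero and invertible, so these groups vanish. Shapiro's lemma gives the assertion.

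By (Q6) and dimension shifting, $\mathrm{Tor}^{\mathbb ZG_t}_{k+1}(\Lambda,\mathbb Z)$ is the tensor product of $\Lambda$ with the module of $k$-cycles of $\mathcal C$. Since $k\le g-3$, this module is a quotient of the acyclic module of $(k+1)$-chains. Therefore
$$\mathrm{Tor}^{\mathbb ZG_t}_{k+1}(\Lambda,\mathbb Z)=0. \tag{4}$$

*The modules $C_i$ are acyclic.* For any $G_t$-module $V$ there is an exact sequence
$$0\to\mathbb ZG_t\otimes_{\mathcal I}V\xrightarrow{\,1-\tau\,}\mathbb ZG_t\otimes_{\mathcal I}V\to V\to0,\qquad \tau(\lambda\otimes z)=\lambda t\otimes t^{-1}z.$$
For $V=C_i$ this is a free resolution. Since $C_i$ is free of finite rank, $\Lambda\otimes_{\mathcal I}C_i$ consists of all Laurent series $\sum t^n\otimes c_n$. On these series $1-\tau$ has inverse $\sum_{n\geq0}\tau^n$. This proves the assertion.

Dimension shifting in (3), together with (4), gives $\Lambda\otimes_{G_t}R=0$. So $1-\tau$ is surjective on $\Lambda\otimes_{\mathcal I}R$. Given $z\in R$, write
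$$1\otimes z=(1-\tau)\sum_{j=1}^N\lambda_j\otimes r_j.$$
Expand $\sum_j\lambda_j\otimes r_j$ as a formal Laurent series $\sum_n t^n\otimes z_n$. Every $z_n$ lies in $\sum_j\mathbb Z\mathcal I\,r_j$. Comparing coefficients gives $z_n=0$ for $n<0$ and $z_n=t^{-n}z$ for $n\ge0$.

So $\{t^{-n}z:n\ge0\}$ is small. The same argument with $t^{-1}$ and $T_c^{-1}$ in place of $t$ and $T_c$ handles the positive powers. Hence $\langle t\rangle$ is tame.

Theorem 3.1 applies, and Theorem A is proved. ∎

## 7. The Johnson kernel

Let $m\geq 1$ and $g\ge2m+2$. By Theorem A there is a contractible free $\mathcal I$-CW complex $E$ whose $m$-skeleton $X$ is cocompact. We need three more quoted results.

**(Q7)** (Renz [R], Bieri–Renz [BR].) For a nonzero homomorphism $\chi:\mathcal I\to\mathbb R$, choose a continuous height function $\eta:E\to\mathbb R$ with $\eta(az)=\chi(a)+\eta(z)$. The ray $[\chi]$ belongs to $\Sigma^m(\mathcal I)$ if there is a constant $c$ such that every sphere of dimension less than $m$ in $X\cap\{\eta\ge0\}$ is null-homotopic in $X\cap\{\eta\ge-c\}$. The set $\Sigma^m(\mathcal I)$ is open in the sphere of rays and is invariant under automorphisms of $\mathcal I$. If it is the whole sphere, then every subgroup containing $[\mathcal I,\mathcal I]$ is of type $F_m$.

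**(Q8)** (Johnson [J2].) With $H=H_1(\Sigma;\mathbb R)$, we have $H_1(\mathcal I;\mathbb R)\cong\wedge^3H/H$, an irreducible algebraic representation of $\mathrm{Sp}_{2g}(\mathbb R)$. Every bounding pair map has nonzero image in it. Also $\mathcal K_g\supset[\mathcal I,\mathcal I]$.

**(Q9)** (Hatcher–Vogtmann [HV].) A *tethered chain* is a pair of curves meeting once, joined by an arc to a fixed boundary interval. On a surface of genus $h$, the complex of systems of disjoint tethered chains is $\lfloor(h-3)/2\rfloor$-connected.

Let $Y$ be the order complex of the poset of simplices of $\mathcal C$ of positive dimension.

**Lemma 7.1.** *The complex $Y$ is $(m-1)$-connected.*

*Proof.* Consider a cobordism of genus $h$ with $p=q=1$. Let $\mathcal S_h$ be the poset of nonperipheral curves separating its two boundary circles, ordered by inclusion of their outgoing sides. We show by induction that $\mathcal S_h$ is $n$-connected for $h\ge2$, where $n=\lfloor(h-3)/2\rfloor$. For $h=2$ this only says that it is nonempty.

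Let $h\ge3$, and let $\mathcal T_h$ be the complex in (Q9), with tethers ending on the outgoing circle. Send a system of at most $h-1$ tethered chains to the frontier of a neighbourhood of its union with that circle. This is a poset map $f$ from the simplices of the $(h-2)$-skeleton of $\mathcal T_h$ to $\mathcal S_h$. That skeleton is $n$-connected.

Build the mapping cylinder poset of $f$ from its domain by adding the elements $c\in\mathcal S_h$ in order of decreasing genus $j$ of the outgoing side. Each addition cones off
$$f^{-1}(\le c)*(\mathcal S_h)_{>c}\cong\mathcal T_j*\mathcal S_{h-j}.$$
By (Q9) and induction, this join is $\big(\lceil j/2\rceil+\lfloor(h-j)/2\rfloor-2\big)$-connected. This includes the case $h-j=1$, where $\mathcal S_1=\emptyset$. In particular the join is $(n-1)$-connected. So $\mathcal S_h$ is $n$-connected.

Each vertex link in $\mathcal C$ is a copy of $\mathcal S_{g-1}$, and so is $(m-1)$-connected. The barycentric subdivision of $\mathcal C$ is obtained from $Y$ by coning off these links. Hence $Y\to\mathcal C$ is an isomorphism on $\pi_i$ for $i<m$. Finally, $\mathcal C$ is $(g-3)$-connected by Theorem C, (Q6) and the Hurewicz theorem. ∎

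**Lemma 7.2.** *If $\chi$ is nonzero on every bounding pair map, then $[\chi]\in\Sigma^m(\mathcal I)$.*

*Proof.* For a vertex $\sigma$ of $Y$, let $b_\sigma$ be the product of those maps $T_aT_{a'}^{-1}$, with $a,a'\in\sigma$, on which $\chi$ is positive. Then $\chi(b_\sigma)>0$. The assignment $\sigma\mapsto b_\sigma$ is $\mathcal I$-equivariant, and adjacent vertices give commuting elements.

Let $\Delta\subset\mathbb R\mathcal I$ be the simplex of finitely supported probability measures on $\mathcal I$, with height function $\int\chi$. It is a contractible free $\mathcal I$-complex. Choose equivariant maps $\mu:X\to\Delta$ and $y:X\to Y$. The second exists by Lemma 7.1. Let $y_\sigma(z)$ be the barycentric coordinates of $y(z)$.

For $n\in\mathbb Z$ and $0\le u\le1$, put $b^{\langle n+u\rangle}=(1-u)b^n+ub^{n+1}$. Using multiplication in $\mathbb R\mathcal I$, define an equivariant homotopy $X\times[0,\infty)\to\Delta$ by
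$$\psi_s(z)=\Big(\prod_\sigma b_\sigma^{\langle s\,y_\sigma(z)\rangle}\Big)\mu(z).$$

On a compact set whose translates cover $X$, only finitely many $\sigma$ and finitely many supports of $\mu(z)$ occur. The factors commute, so up to left translation only finitely many supports of $\psi_s(z)$ occur, for all $s$ and $z$ together. Thus $\psi$ has image in a cocompact subcomplex. Moreover, the height of $\psi_s(z)$ exceeds that of $\mu(z)$ by
$$s\sum_\sigma y_\sigma(z)\chi(b_\sigma)\ge\varepsilon s$$
for a fixed $\varepsilon>0$.

Compose $\psi$ with an equivariant map $\Delta\to E$, and precede it by an equivariant homotopy from the inclusion $X\subset E$. We obtain a homotopy $\psi'_s$ of that inclusion, with image in one cocompact subcomplex $E_0$. It satisfies
$$\eta(\psi'_s(z))\ge\eta(z)+\varepsilon s-c$$
for a constant $c$.

A sphere of dimension less than $m$ in $X\cap\{\eta\ge0\}$ bounds a disc in $X$. Take the track of the sphere under $\psi'$ up to a large time $s$, together with the image of the disc under $\psi'_s$. This fills the sphere in $E_0\cap\{\eta\ge-c\}$. Cellular approximation moves the filling into $X$. It changes heights by a uniformly bounded amount, because $E_0$ is cocompact. ∎

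*Proof of Theorem B.* We finish with a Zariski-irreducibility argument, an idea taken from [CEP].

Suppose the complement of $\Sigma^m(\mathcal I)$ is nonempty. It is compact and $\Gamma$-invariant, so it contains a minimal nonempty closed invariant set $\mathcal Z$. By Lemma 7.2, $\mathcal Z$ is covered by the countably many hyperplanes $\{\chi(b)=0\}$, where $b$ is a bounding pair map. By Baire's theorem, one of them contains a nonempty relatively open subset of $\mathcal Z$. By minimality and compactness, finitely many translates of this subset cover $\mathcal Z$.

So for $[\chi]\in\mathcal Z$ there are bounding pair maps $b_1,\dots,b_N$ with
$$\prod_{i=1}^N(\gamma\chi)(b_i)=0\quad\text{for all }\gamma\in\Gamma.$$
Since $\Gamma$ is Zariski dense in the irreducible variety $\mathrm{Sp}_{2g}$, one factor vanishes identically. The $\mathrm{Sp}_{2g}(\mathbb R)$-orbit of $\chi$ then lies in a proper hyperplane, contradicting (Q8).

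Hence $\Sigma^m(\mathcal I)$ is the whole sphere, and (Q7) gives Theorem B. ∎
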